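\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\bP{{\mathbb P}} \def\bE{{\mathbb E}} \def\bR{{\mathbb R}} \def\bZ{{\mathbb Z}}
\def\sC{{\mathcal C}} \def\sE{{\mathcal E}} \def\sR{{\mathcal R}}
\def\sT{{\mathcal T}} \def\sG{{\mathcal G}} \def\sK{{\mathcal K}}
\def\sA{{\mathcal A}} \def\sN{{\mathcal N}}
\def\Ci{\sC_\infty} \def\om{\omega} \def\eps{\varepsilon} \def\vp{\varphi}
\def\pd{\partial} \def\lam{\lambda}
\def\diam{\mathop{\rm diam}}
\def\proof{\medskip\noindent{\sl Proof. }}
\def\qed{\hfill$\square$\bigskip}

\begin{document}

\title{\bf The Sharp Rate in the Local Limit Theorem\\ for Percolation Clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the rate of convergence in the quenched local limit theorem for random
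walk on the infinite cluster of supercritical bond percolation on $\bZ^d$. For
all $d\ge2$ the uniform error has exact order $n^{-1/2}\log n$. For $d\ge3$ we
also find the constant, which is an explicit multiple of the correlation length
of the finite clusters. The proof gives sharp tail bounds for the corrector, and
the exact size of the error in the asymptotics of the Green's function.
\end{abstract}

\section{Introduction}

Let $d\ge2$, and let $\om=(\om_e)$ be Bernoulli bond percolation on $\bZ^d$ with
parameter $p\in(p_c,1)$ and law $\bP$; see \cite{Gr}. Write $\sC(x)$ for the
open cluster of $x$ and $\Ci$ for the infinite cluster. Let $X$ be one of the two
usual discrete time walks on $\Ci$. It crosses each open edge at $x$ with
probability $1/\mu_x$, and otherwise stays put. For the `myopic ant' $\mu_x$ is
the number of open edges at $x$, and for the `blind ant' $\mu_x=2d$. We put
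$\mu_x=0$ off $\Ci$. Let $Y$ be the walk which makes the steps of $X$ at the
times of a rate one Poisson process, and set
$$ p_n(x,y)=\frac{P^x_\om(X_n=y)}{\mu_y},\qquad
   q_t(x,y)=\frac{P^x_\om(Y_t=y)}{\mu_y}. $$

Gaussian bounds for $q_t$ are due to Barlow \cite{B}, and the quenched
invariance principle was proved in \cite{SS,BB,MP}. From these Barlow and Hambly
\cite{BH} derived a local limit theorem. To state it, let $[x]$ be a point of
$\Ci$ closest to $x\in\bR^d$, let $k_t(x)=(2\pi Dt)^{-d/2}e^{-|x|^2/2Dt}$ where
$D$ is the diffusion constant of the walk, and let $a=\bE\mu_0$. Fix $T_1>0$,
and let $E_n$ be either of the quantities
\begin{align*}
 &\sup_{x\in\bR^d}\sup_{t\ge T_1}\Big|\tfrac12 n^{d/2}
   \big(p_{\lfloor nt\rfloor}+p_{\lfloor nt\rfloor+1}\big)(0,[\sqrt n x])
   -a^{-1}k_t(x)\Big|,\\
 &\sup_{x\in\bR^d}\sup_{t\ge T_1}\Big|n^{d/2}q_{nt}(0,[\sqrt n x])-a^{-1}k_t(x)\Big|.
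\end{align*}
Theorem 1.1 of \cite{BH} says that $E_n\to0$ a.s.\ on $\{0\in\Ci\}$. It gives no
rate. Quantitative homogenization on $\Ci$ was developed later, in
\cite{AD,Da,Gu}. The best rate we know of is that of Dario and Gu \cite{DG}. For
the variable speed walk, which is the blind ant in continuous time, they obtained
an error $O(n^{-1/2+\delta})$ for every $\delta>0$.

Our main result gives the true rate, for all of these walks. It involves the
correlation length $\xi=\xi(d,p)\in(0,\infty)$ defined by
\begin{equation}\label{xi}
 \frac1\xi=-\lim_{s\to\infty}\frac1s\log\bP\big(s\le\diam\sC(0)<\infty\big),
\end{equation}
where $\diam$ is the Euclidean diameter (see Lemma \ref{l:xi}). Set
$$ \Lambda=\frac{d\,\xi}{2a\,(2\pi D)^{d/2}\sqrt{eD}}. $$

\begin{theorem}\label{t:main}
Let $X$ be the myopic or the blind ant. The following hold $\bP$-a.s.\ on
$\{0\in\Ci\}$, for both choices of $E_n$.\\
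(a) If $d\ge3$ then
$$ \lim_{n\to\infty}\frac{\sqrt n}{\log n}\,E_n=\Lambda\,T_1^{-(d+1)/2}. $$
(b) If $d=2$ then, with a constant $C=C(p)<\infty$,
$$ \tfrac12\Lambda\,T_1^{-3/2}\le\liminf_{n\to\infty}\frac{\sqrt n}{\log n}E_n
   \le\limsup_{n\to\infty}\frac{\sqrt n}{\log n}E_n\le C\,T_1^{-3/2}. $$
\end{theorem}

The logarithm comes from dangling ends, that is, finite pieces of $\Ci$ attached
to the rest by one edge. The heat kernel is almost constant on such a piece,
while the Gaussian is not. The work lies in showing that nothing else produces a
larger error.

Let $\vp(x)=x+\chi(x)$ be the harmonic embedding of $\Ci$. Thus $\vp$ is harmonic
on $\Ci$, and the corrector $\chi:\Ci\to\bR^d$ grows sublinearly. We normalise by
$\chi([0])=0$. Put $\beta=\frac12$ if $d=2$ and $\beta=0$ if $d\ge3$, and let
$\sigma(r)=(\log(2+r))^\beta$. In Theorem \ref{t:harm} we show that $q_t(0,y)$
equals $a^{-1}k_t(\vp(y))$ up to an error
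$t^{-(d+1)/2}(\log t)^{\beta+\eps}$. This reduces Theorem \ref{t:main} to the
following result.

\begin{theorem}\label{t:cor}
(a) For all $x,y\in\bZ^d$ and $s>0$,
$$ \bP\big(x,y\in\Ci,\ |\chi(x)-\chi(y)|\ge s\big)
   \le C\exp\Big(-c\min\Big\{s,\frac{s^2}{\sigma(|x-y|)^2}\Big\}\Big). $$
(b) A.s.\ on $\{0\in\Ci\}$, the ratio $\max\{|\chi(x)|:x\in\Ci,|x|\le R\}/\log R$
converges to $d\xi$ if $d\ge3$. If $d=2$ it eventually lies between two positive
constants which depend only on $p$.
\end{theorem}

Dario \cite{Da} proved that $|\chi(x)-\chi(y)|/\sigma(|x-y|)$ has a stretched
exponential tail with a small exponent. He conjectured that every exponent below
$2(d-1)/d$ is possible \cite[Conjecture 1.1]{Da}; the optimal exponent is still
described as unclear in \cite{GQ}. For Bernoulli percolation Theorem \ref{t:cor}
proves the conjecture when $d=2$, with the endpoint exponent $1$. When $d\ge3$ it
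shows that the best exponent is $1$, so the conjecture fails. (By a union bound,
a larger exponent would contradict (b).)

As an application we consider, for $d\ge3$, the Green's function
$g(x,y)=\int_0^\infty q_t(x,y)\,dt$. Let $C_0=\Gamma(\frac d2-1)/(2\pi^{d/2}aD)$.
By \cite{BH} we have $g(0,y)\sim C_0|y|^{2-d}$, and by \cite{DG} the error is
$O(|y|^{1-d+\delta})$.

\begin{theorem}\label{t:green}
Let $d\ge3$. Then a.s.\ on $\{0\in\Ci\}$,
$$ \limsup_{y\in\Ci,\ |y|\to\infty}\frac{|y|^{d-1}}{\log|y|}
   \Big|g(0,y)-C_0|y|^{2-d}\Big|=d(d-2)\,\xi\,C_0 . $$
\end{theorem}

\noindent{\bf Remark.} When $d=2$ we obtain the order of $E_n$, but we do not
prove that $\sqrt nE_n/\log n$ converges. In that dimension the large scale
fluctuations of $\chi$ should also contribute to the constant. We note too that
\cite{Da,DG} allow the open edges to carry random conductances, and that
\cite{DG} bounds the tail of the time after which its estimate holds. We do not
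pursue either point.

\medskip
Section 2 lists the results we use. In Section 3 we bound the mean exit position
of the walk from a box. This is the key step: Talagrand's inequality lets us
compare a rare environment with a typical one, and we use the harmonic embedding
of the typical one as a test function. Section 4 adds the effect of distant
edges, by the sensitivity method of Naddaf and Spencer and of Gloria and Otto
\cite{GO}, and proves Theorem \ref{t:cor}. Section 5 proves the local limit
theorem in harmonic coordinates. Theorems \ref{t:main} and \ref{t:green} are
proved in Sections 6 and 7.

The letters $c,C$ denote positive constants whose values can vary. They depend on
$d$, $p$ and on any exponents that have been fixed.

\section{Estimates for percolation clusters}

We write $|\cdot|$ for the Euclidean norm, $B(x,r)=\{z\in\bZ^d:|z-x|_\infty\le r\}$
and $B(r)=B(0,r)$. The norm of $L^m(\bP)$ is $\|\cdot\|_m$. Ties in the
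definition of $[x]$ are broken lexicographically. `Connected' refers to open
edges, and $\pd A$ is the set of open edges with exactly one endpoint in $A$. For
an edge $e=\{z,z'\}$, with a fixed orientation, let $\nabla f(e)=f(z')-f(z)$ and
$f_e=\frac12(f(z)+f(z'))$. Then $\nabla(fh)=f_e\nabla h+h_e\nabla f$. Set
\begin{gather*}
 \Delta f(z)=\sum_{z'}\om_{zz'}(f(z')-f(z)),\qquad
 |\nabla f|(z)=\sum_{z'}\om_{zz'}|f(z')-f(z)|,\\
 \sE(f,h)=\sum_e\om_e\nabla f(e)\nabla h(e).
\end{gather*}
The generator of $Y$ is $\mu^{-1}\Delta$. We often use {\sl finite energy}: if
the states of $k$ fixed edges are reset to prescribed values, then an event of
probability $\pi$ is mapped to one of probability at least
$(p\wedge(1-p))^k\pi$. Let $F(s)=\bP(s\le\diam\sC(0)<\infty)$.

\begin{theorem}\label{t:perc}
(a) $F(n)\le Ce^{-cn}$, and $\bP(\Ci\cap B(n)=\emptyset)\le Ce^{-cn^{d-1}}$.\\
(b) With probability at least $1-Ce^{-cn}$, the restriction of $\om$ to $B(n)$
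has a cluster which crosses the box, and its other clusters have diameter less
than $n/20$.\\
(c) With probability at least $1-\exp(-cM^{1-1/d})$, every finite connected
$A\subset\Ci$ with $0\in A$ and $|A|\ge M$ has $|\pd A|\ge c|A|^{1-1/d}$.\\
(d) Let $d=2$. With probability at least $1-Ce^{-cs}$, a $256s\times s$ rectangle
has at least $cs$ edge-disjoint open crossings in the long direction.
\end{theorem}

For (a) and (b) see \cite[Chapters 7, 8]{Gr} and \cite{PP}. Part (c) is
\cite[Theorem 1.2]{Pe}. Part (d) follows from \cite[Theorem 2.45]{Gr} and the
exponential decay of dual connections, as in \cite[Theorem 11.22]{Gr}.

When $d=2$ we take $g(z,x)=\int_0^\infty(q_t(z,x)-q_t(x,x))dt$, for the blind ant
walk. In all dimensions $-\Delta g(\cdot,x)=\delta_x$.

\begin{theorem}\label{t:an}
There are $\theta>0$ and identically distributed r.v.\ $S_x\ge1$, with
$\bP(S_x\ge n)\le Ce^{-n^c}$, such that the following hold for $x,y,y'\in\Ci$.\\
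(a) The graph distance between $x$ and $y$ is at most $C(|x-y|\vee S_x)$.\\
(b) For $t\ge S_x$,
$q_t(x,y)\le Ct^{-d/2}\exp(-c\min\{|x-y|^2/t,|x-y|\})$. The same bound holds for
$p_t$ when $t$ is an integer.\\
(c) For $t\ge2S_x$,
$|q_t(x,y)-q_t(x,y')|\le Ct^{-d/2}\big((|y-y'|\vee S_y)/\sqrt t\big)^\theta$.\\
(d) Let $z\in\bZ^d$ and $S_z\le r\le R/2$. If $\Delta f=0$ on $\Ci\cap B(z,R)$ then
$$ \inf_{b\in\bR}\ r^{-d}\sum_{\Ci\cap B(z,r)}(f-b)^2
   \le C\Big(\frac rR\Big)^2R^{-d}\sum_{\Ci\cap B(z,R)}f^2 . $$
(e) Let $|y-x|\ge S_x$. If $d\ge3$ then $g(y,x)\le C|y-x|^{2-d}$. If $d=2$ then
$|g(y,x)+c_0\log|y-x|-K_x|\le C|y-x|^{-1/2}$, where $c_0$ is a constant and $K_x$
does not depend on $y$.
\end{theorem}

Part (a) is from \cite{AP}. For (b) see \cite[Theorem 1]{B} and
\cite[Theorems 2.2 and 5.1]{BH}; the long range part is the
Carne--Varopoulos--Davies bound. Part (c) follows from (a), (b) and
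\cite[Theorem 3.1, Proposition 3.2 and Lemma 5.3]{BH}. Part (d) is
\cite[Theorem 2(iii)]{AD} with $k=0$, combined with the lower bound on the volume
of $\Ci$ in large boxes. Part (e) follows from \cite[Theorem 2]{DG}. By (d),
sublinear harmonic functions are constant, so $\chi$ is unique.

Let $J_{ij}(z)=1_{\{z\in\Ci\}}\,\om_{z,z+e_i}\,(\vp_j(z+e_i)-\vp_j(z))$ be the flux.

\begin{theorem}\label{t:hom}
(a) {\rm\cite[Theorem 1]{Da}} For all $x,y\in\bZ^d$ and $s>0$,
$$ \bP\big(x,y\in\Ci,\ |\chi(x)-\chi(y)|\ge s\,\sigma(|x-y|)\big)\le Ce^{-s^c}. $$
(b) {\rm\cite[Proposition 1.1]{Gu}} There is $\bar a>0$ such that, if $R\ge1$ and
$0\le Q(z)\le R^{-d}(1\vee|z|/R)^{-(d+1)/2}$, then for all $m\ge1$
$$ \Big\|\sum_zQ(z)(J_{ij}(z)-\bar a\delta_{ij})\Big\|_m\le C_mR^{-d/2}. $$
\end{theorem}

We take $D=2\bar a/a$ as the definition of $D$. Theorem \ref{t:main} then shows
that $a$ and $D$ are the constants of \cite{BH}. Summing over the values of $[x]$
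and $[y]$, and using Theorems \ref{t:perc}(a) and \ref{t:hom}(a), gives
\begin{equation}\label{chimom}
 \|\chi([x])-\chi([y])\|_m\le Cm^C\sigma(|x-y|),\qquad m\ge1 .
\end{equation}

We need two concentration inequalities. The first is Talagrand's convex distance
inequality \cite[Theorem 4.1.1]{Ta}. Let $\sT$ be a set of configurations on a
finite set of edges, with $\bP(\sT)\ge\frac12$. Then, with probability at least
$1-2e^{-s^2/4}$, the configuration $\om$ has the following property:
\begin{equation}\label{tal}
 \hbox{for all weights $c_e\ge0$ there is $\eta\in\sT$ with }
 \sum_ec_e|\om_e-\eta_e|\le s\Big(\sum_ec_e^2\Big)^{1/2}.
\end{equation}
The second is the moment form of the Efron--Stein inequality
\cite[Theorem 2]{BBLM}. Let $D_eV$ be the absolute change in a r.v.\ $V$ when the
state of $e$ is switched, and let $U$ be a set of edges. Then
\begin{equation}\label{es}
 \|V-\bE(V|\om_U)\|_m\le C\sqrt m\,\Big\|\sum_{e\notin U}(D_eV)^2\Big\|_{m/2}^{1/2},
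 \qquad m\ge2 .
\end{equation}
(Apply the inequality with $\om_U$ fixed. It extends to infinitely many edges by
martingale convergence.)

The next lemma adapts the concatenation argument of \cite{CCGKS} to a general
direction. We will use the construction as well as the statement.

\begin{lemma}\label{l:xi}
The limit in \eqref{xi} exists, and $0<\xi<\infty$.
\end{lemma}

\proof For $y\ne0$ let $\pi(y)$ be the probability that $y\in\sC(0)$ and
$\diam\sC(0)=|y|$. On this event $\sC(0)$ lies in the slab
$\{0\le z\cdot y\le|y|^2\}$. By symmetry it is enough to consider $y$ with
$y_1=|y|_\infty$ and $y_2\ge0$. Let $\hat y=y+3e_1$,
$\kappa_0=(p\wedge(1-p))^{4d}$, and
$$ \gamma=\inf_y\ |\hat y|^{-1}\log\frac1{\kappa_0\pi(y)}\in[0,\infty). $$
Translate the event by $j\hat y$, for $0\le j<k$. An edge changes $z\cdot y$ by
at most $y_1$, and the slabs are separated by gaps of $3y_1$, so these $k$ events
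are independent. For each $j$, open the three edges of the segment from
$j\hat y+y$ to $(j+1)\hat y$, and close all other edges at its two interior
vertices. By finite energy the resulting event $\sA_k(y)$ satisfies
\begin{equation}\label{chain}
 \bP(\sA_k(y))\ge(\kappa_0\pi(y))^k .
\end{equation}
On $\sA_k(y)$ the origin lies in a finite connected set whose only open boundary
edge is $\{k\hat y-e_1,k\hat y\}$. This event does not depend on the edges with
both ends in the half-space $\{z\cdot y\ge k\hat y\cdot y\}$.

Closing the boundary edge gives $F(k|\hat y|-1)\ge c(\kappa_0\pi(y))^k$. Hence
$\limsup -s^{-1}\log F(s)\le\gamma$, and $\gamma>0$ by Theorem \ref{t:perc}(a).
In the other direction, summing over the pair of points which realises the
diameter,
$$ F(s)\le\sum_{|y|\ge s}(2|y|+1)^d\pi(y)
   \le C\sum_{|y|\ge s}|y|^de^{-\gamma|y|}. $$
So the limit exists and equals $\gamma$. \qed

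\section{Exit from a box}

In this section and the next $H$ is a large integer, and we study events of
probability $e^{-H}$. Set
$$ \alpha=\frac1{20d},\qquad\rho=\lceil H^\alpha\rceil,\qquad
   \hat H=\begin{cases}H&\hbox{if }d=2,\\ H^{1-\alpha}&\hbox{if }d\ge3.\end{cases} $$
Let $\sR_H(x)$ be the effective resistance from $x$ to $\{z:|z-x|_\infty\ge H^2\}$.
We define a r.v.\ $\varrho_H(x)$ which measures the depth of an almost dangling
end at $x$. If $d=2$, or if $\sR_H(x)\le H^{1/4}$, put $\varrho_H(x)=0$.
Otherwise let $\varrho_H(x)$ be the maximum of $|z-x|$ over all $z\in A$ and all
connected $A$ such that
$$ x\in A,\qquad|A|<H^2,\qquad|\pd A|\le H^{4/5}. $$
This depends only on the edges in $B(x,H^2)$. Closing $\pd A$ turns $A$ into a
finite cluster. Summing over the possible sets $\pd A$ and using finite energy,
we obtain
\begin{equation}\label{vrho}
 \bP(\varrho_H(x)\ge s)\le\exp(CH^{4/5}\log H)\,F(s),\qquad s>0 .
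\end{equation}

Call a vertex {\sl large} if its cluster has diameter at least $\rho$. A {\sl
site} is a point of $\rho\bZ^d$. A site $z$ is {\sl good} if $B(z,\rho)$ contains
a large vertex, and any two large vertices of $B(z,6\rho)$ are connected inside
$B(z,8\rho)$. Otherwise it is {\sl bad}. This depends only on the edges in
$B(z,8\rho)$, and by Theorem \ref{t:perc}(b) a site is bad with probability at
most $Ce^{-c\rho}$.

Fix an integer $K\ge2$ and let $N=H^K$. Let $\tau$ be the hitting time by $X$ of
$\{|z|_\infty=N\}$, and let $b(x)=E^x_\om X_\tau-x$.

\begin{proposition}\label{p:exit}
For large $H$, with probability at least $1-e^{-H}$,
$$ |b(x)|\le\varrho_H(x)+C\hat H\qquad\hbox{for all }x\in\Ci\cap B(N/2). $$
\end{proposition}

We first describe the event on which this holds. Let $\sT$ be the set of
configurations $\eta$ on the edges of $B(2N)$ for which there is
$\psi:B(2N)\to\bR^d$ such that
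\begin{equation}\label{psi}
 \psi\hbox{ is $\eta$-harmonic at each point of }B(2N-1),\qquad|\psi(z)-z|\le\rho .
\end{equation}
Then $\bP(\sT)\ge\frac12$ for large $H$. Indeed we can take $\psi=\vp$ on $\Ci$,
and on each finite cluster let $\psi$ be the position of one of its vertices.
Since $\rho$ is a power of $N$, \eqref{psi} holds with high probability by
Theorems \ref{t:perc}(a) and \ref{t:hom}(a).

Let $r=C_1H$ and $M=C_1H^{d/(d-1)}$, with $C_1$ a large integer. The following
hold together with probability at least $1-e^{-H}$.
\begin{itemize}
\item[(i)] Finite clusters meeting $B(3N)$ have diameter at most $r$, and
$|[z]-z|\le r$ for $z\in B(3N)$.
\item[(ii)] There are at most $CH/\rho$ bad sites in $B(2N)$.
\item[(iii)] If $d\ge3$, the inequality of Theorem \ref{t:perc}(c) holds with $0$
replaced by any point of $B(N)$. If $d=2$, the crossings of Theorem
\ref{t:perc}(d) exist for all rectangles meeting $B(N)$ with $r\le s\le N$.
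\item[(iv)] Property \eqref{tal} holds for $\sT$ with $s=3\sqrt H$.
\end{itemize}
Here (i) and (iii) are union bounds over polynomially many events. For (ii),
split the sites into $17^d$ independent classes. The probability that a given
class contains $n$ bad sites is at most $(CN^de^{-c\rho})^n\le e^{-c\rho n/2}$.

Assume (i)--(iv), and fix $x\in\Ci\cap B(N/2)$. Let $G\ge0$ be the Green's
function of the box: $-\Delta G=\delta_x$ on $B(N-1)$, and $G=0$ off
$\Ci\cap B(N-1)$. For any function $f$,
\begin{equation}\label{dyn}
 E^x_\om f(X_\tau)-f(x)=-\sE(G,f).
\end{equation}
By the maximum principle, for $t>0$ the sets $\{G\ge t\}$ and $\{G>t\}$ are
connected and contain $x$, unless they are empty. For $0\le s<t$ let
$G_{s,t}=(G\wedge t-s)_+$. Then
\begin{equation}\label{trunc}
 \sE(G_{s,t},G_{s,t})\le\sE(G,G_{s,t})=G_{s,t}(x)\le t-s .
\end{equation}

\begin{lemma}\label{l:level}
There is $\lam\le C\log N$ such that $u=G\wedge\lam$ has the following
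properties.\\
(a) If $y,y'\in\Ci$ and $|y-y'|_\infty\le10r$ then $|u(y)-u(y')|\le\kappa$, where
$\kappa=C$ if $d=2$ and $\kappa=\rho^{1-d}$ if $d\ge3$.\\
(b) If $|\psi(z)-z|\le\rho$ on $B(N)$ then
$|\sE(G-u,\psi)|\le\varrho_H(x)+C\hat H$.
\end{lemma}

\proof For any $\lam\ge0$ let $A=\{G>\lam\}$. The function $u$ is superharmonic
on $B(N-1)$. So if $A\ne\emptyset$ then $-\Delta(G-u)=\delta_x-\nu$, where $\nu$
is a probability measure carried by $A$ and its neighbours. Hence
\begin{equation}\label{sweep}
 |\sE(G-u,\psi)|=\Big|\psi(x)-\sum_z\nu(z)\psi(z)\Big|
 \le\max_{z\in A}|z-x|+1+2\rho .
\end{equation}
If $A=\emptyset$ then (b) is trivial.

\smallskip\noindent{\sl The case $d\ge3$.} We bound the volume of the level sets
by an argument of the type used in \cite{BK,LMS}. Suppose $t_0>0$ and
$|\{G\ge t_0\}|\ge M$. As long as $t_i>0$, set $A_i=\{G\ge t_i\}$ and
$t_{i+1}=t_i-2/|\pd A_i|$. Since $\sum_{\pd A_i}|\nabla G|=1$, at least half of
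the edges of $\pd A_i$ have $|\nabla G|\le2/|\pd A_i|$. So if $t_{i+1}>0$ then
$|A_{i+1}|\ge|A_i|+|\pd A_i|/4d$. By (iii) this gives
$|A_i|^{1/d}\ge M^{1/d}+ci$. The box is finite, so eventually $t_i\le0$, and
$$ t_0\le C\sum_{i\ge0}(M^{1/d}+ci)^{1-d}\le CM^{-(d-2)/d}\le CH^{-1/2}. $$
As $\kappa\ge cH^{-1/20}$, it follows that $|\{G\ge\kappa/2\}|<M\le CH^{3/2}$.
By Cauchy--Schwarz and \eqref{trunc},
$$ \int_{\kappa/2}^\kappa|\pd\{G>t\}|\,dt
   =\sum_e\om_e|\nabla G_{\kappa/2,\kappa}(e)|\le C(M\kappa)^{1/2}. $$
We can therefore choose $\lam\in[\kappa/2,\kappa]$ with
$|\pd A|\le C(M/\kappa)^{1/2}\le H^{4/5}$. Then (a) holds since
$0\le u\le\kappa$.

If $\sR_H(x)>H^{1/4}$ then (b) follows from \eqref{sweep} and the definition of
$\varrho_H$. Otherwise consider $v=G-u$, which vanishes off
$A\subset B(x,H^2-1)$. We have $\sE(v,v)\le v(x)$ by \eqref{trunc}, and
$v(x)^2\le\sR_H(x)\sE(v,v)$. So $\sE(v,v)\le H^{1/4}$, and
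$$ |\sE(v,\psi)|\le(1+2\rho)(2dMH^{1/4})^{1/2}\le CH^{9/10}\le C\hat H . $$

\noindent{\sl The case $d=2$.} Let
$$ G^+(s)=\max_{y\in\Ci,\,|y-x|_\infty\ge s}G(y),\qquad
   G^-(s)=\min_{y\in\Ci,\,|y-x|_\infty\le s}G(y). $$
Suppose that a box of side $Cs$ contains $cs$ connected open subgraphs, which use
each edge at most four times in total. Suppose also that each of them meets both
$\{G\le t\}$ and $\{G\ge t'\}$, where $0\le t<t'$. By Cauchy--Schwarz and
\eqref{trunc},
$$ cs(t'-t)\le\sum_{e\ {\rm in\ the\ box}}\om_e|\nabla G_{t,t'}(e)|
   \le Cs(t'-t)^{1/2}, $$
and so $t'-t\le C$.

We apply this twice, for integers $r\le s\le N/8$. First, by (i) and (iii) there
are $cs$ edge-disjoint paths in $\Ci$ from $B(x,s)$ to distance $256s$ from $x$.
Thus
\begin{equation}\label{rad}
 G^-(s)\le G^+(256s)+C .
\end{equation}
Second, the crossings of four rectangles give $cs$ open circuits around $x$ in
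the annulus $\{s\le|z-x|_\infty\le2s\}$. Suppose $G^+(2s)>G^-(s)$. By the maximum
principle, $\{G\ge G^+(2s)\}$ contains an open path from $x$ to distance $2s$. By
the minimum principle, $\{G\le G^-(s)\}$ contains an open path from $B(x,s)$ to
$\{|z|_\infty=N\}$. Both paths meet every circuit. So in any case
\begin{equation}\label{circ}
 G^+(2s)\le G^-(s)+C .
\end{equation}
Hence $G^+(2s)\le G^+(256s)+C$. Since $G^+$ is decreasing and $G^+(2N)=0$, we get
$G^+(2s)\le C$ for $s\ge N/128$, and by iteration $G^+(2r)\le C\log N$. For
$r\le s<N/128$ we have $G^+(2s)\le G^+(32s)+C$, and we can apply \eqref{circ} at
$16s$. Thus
$$ G^+(2s)\le G^-(16s)+C\qquad\hbox{for all integers }s\ge r. $$
Take $\lam=G^+(2r)$. Then $A\subset B(x,2r)$, and \eqref{sweep} gives (b). For
(a), suppose $y$ is the closer of the two points to $x$, and put
$s=r\vee\lfloor|y-x|_\infty/2\rfloor$. Both points lie in $B(x,16s)$, so $u(y)$
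and $u(y')$ lie in $[G^+(2s)-C,G^+(2s)]$. \qed

\noindent{\sl Proof of Proposition \ref{p:exit}.} Let $u$ be as in Lemma
\ref{l:level}. By \eqref{trunc}, $\sE(u,u)\le\lam$. By \eqref{dyn} and Lemma
\ref{l:level}(b), it is enough to find $\psi$ with $|\psi(z)-z|\le\rho$ and
$|\sE(u,\psi)|\le C\hat H$.

We begin by redefining $u$ off $\Ci$. For $y$ in a finite cluster, let $y_0$ be
the lexicographically first vertex of that cluster. If $y$ is large, put
$y^\circ=y$. If not, let $y^\circ$ be a large vertex nearest to $y_0$ in the norm
$|\cdot|_\infty$, chosen as a function of $y_0$. Put $y^*=y$ for $y\in\Ci$,
$y^*=[y_0]$ for other large $y$, and $y^*=(y^\circ)^*$ for the remaining $y$. For
$y\in B(2N)$ set $u(y)=u(y^*)$. By (i), $|y-y^*|_\infty\le4r$. So the new $u$
vanishes off $B(N+4r)$. It is constant on finite clusters, so $\sE(u,\cdot)$ has
not changed. Let $\bar u(y)$ be the average of $u$ over $B(y,\rho)$. By Lemma
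\ref{l:level}(a),
\begin{equation}\label{ubar}
 |\bar u-u|\le\kappa,\qquad|\nabla\bar u(e)|\le\kappa/\rho\quad\hbox{for all }e .
\end{equation}

Choose $\zeta:\bZ^d\to[0,1]$ with $|\nabla\zeta(e)|\le1/\rho$, equal to $1$
within $|\cdot|_\infty$-distance $2\rho$ of the bad sites in $B(3N/2)$, and to
$0$ beyond distance $3\rho$ from them. Set
$$ c_e=(1-\zeta_e)|\nabla u(e)|, $$
for all edges $e=\{y,y'\}$, open or closed. If $c_e>0$ then there is a good site
$z$ with $y,y'\in B(z,\rho)$. The vertices $y^\circ$ and $(y')^\circ$ then lie in
$B(z,6\rho)$, and so are joined by an open path in $B(z,8\rho)$. Since
$u(y)=u(y^\circ)$, the quantity $c_e^2$ is at most $C\rho^d$ times the energy of
$u$ in $B(z,8\rho)$. Summing over $e$,
$$ \sum_ec_e^2\le C\rho^{2d}\lam . $$

Let $\eta\in\sT$ be given by (iv) for these weights, and let $\psi$ satisfy
\eqref{psi}. The function $\tilde u=(1-\zeta)u+\zeta\bar u$ vanishes off
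$B(3N/2)$, so $\sum_e\eta_e\nabla\tilde u\nabla\psi=0$. Subtracting this from
$\sE(u,\psi)$ gives
\begin{align*}
 \sE(u,\psi)&=\sum_e(\om_e-\eta_e)(1-\zeta_e)\nabla u\nabla\psi
   +\sum_e\om_e\zeta_e\nabla u\nabla\psi\\
  &\qquad-\sum_e\eta_e\big(\zeta_e\nabla\bar u+(\bar u-u)_e\nabla\zeta\big)\nabla\psi
  \ =\ I_1+I_2-I_3 .
\end{align*}
We have $|\nabla\psi(e)|\le1+2\rho$. By the choice of $\eta$,
$$ |I_1|\le C\rho^{d+1}(H\lam)^{1/2}\le CH^{2/3}. $$
By (ii), $\zeta_e\ne0$ for at most $CH\rho^{d-1}$ edges, and so
$$ |I_2|\le C\rho(H\rho^{d-1}\lam)^{1/2}\le CH^{2/3}. $$
For a bad site $z\in B(3N/2)$, the function $\psi$ is $\eta$-harmonic on
$B(z,8\rho)$, and $|\psi-z|\le C\rho$ there. Caccioppoli's inequality gives
$\sum_{e\subset B(z,4\rho)}\eta_e|\nabla\psi|^2\le C\rho^d$. By Cauchy--Schwarz
the same bound holds without the square. Using (ii) and \eqref{ubar},
$$ |I_3|\le C\cdot\frac H\rho\cdot\frac\kappa\rho\cdot\rho^d
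   =C\kappa\rho^{d-2}H\le C\hat H . $$
This completes the proof. \qed

\section{The corrector}

We first deal with points whose distance is polynomial in $H$.

\begin{lemma}\label{l:near}
Fix $K$. For large $H$, with probability at least $1-Ce^{-H}$,
$$ |\chi(x)-\chi(y)|\le\varrho_H(x)+\varrho_H(y)+C\hat H
   \qquad\hbox{for all }x,y\in\Ci\cap B(H^K). $$
\end{lemma}

\proof Let $L=H^K$. Increasing $K$, we can assume that $\bP(S_0>L)\le e^{-H}$. Let
$N=H^{K'}$, and define $b$ and $\tau$ using this $N$. As $\vp$ is harmonic,
$\chi=b+f$ on $\Ci\cap B(N)$, where $f(x)=E^x_\om\chi(X_\tau)$ is harmonic on
$\Ci\cap B(N-1)$. By Theorem \ref{t:hom}(a) there is $C_2$, not depending on
$K'$, such that for large $H$ the oscillation of $\chi$ on $\Ci\cap B(N)$ is at
most $H^{C_2}$ with probability at least $1-e^{-H}$. The same bound then holds
for $f$. By Theorem \ref{t:an}(d) the oscillation of $f$ on $\Ci\cap B(L)$ is at
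most $CL^{1+d/2}H^{C_2}/N$, which is less than $1$ if $K'$ is large. Now apply
Proposition \ref{p:exit}. \qed

Distant edges have a sub-Gaussian effect.

\begin{lemma}\label{l:far}
There is an integer $K\ge3$ with the following property. Let $x,y\in\bZ^d$ and
$V=\chi([x])-\chi([y])$. Let $U$ be the set of edges which meet
$B(x,H^K)\cup B(y,H^K)$. Then for large $H$,
$$ \|V-\bE(V|\om_U)\|_{2H}\le C\sqrt H\,\sigma(|x-y|). $$
\end{lemma}

\proof Write $\sigma=\sigma(|x-y|)$. By \eqref{es} it is enough to show that
$\|\sum_{e\notin U}(D_eV)^2\|_H\le C\sigma^2$. Let $e=\{z,z'\}\notin U$ and
$r=|z-x|_\infty\wedge|z-y|_\infty$. We say that $e$ is in shell $j$ if
$2^j\le r<2^{j+1}$. Put $h=\lceil2^{j\alpha}\rceil$. In the treatment of $e$, all
objects refer to the configuration $\om^e$ obtained from $\om$ by closing $e$.
The law of $\om^e$ has density at most $(1-p)^{-1}$ with respect to $\bP$.

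Let $\sG_e$ be the event that:
\begin{itemize}
\item finite clusters containing $z$ or $z'$ have diameter less than $h$;
\item $|[x]-x|$, $|[y]-y|$, $S_{[x]}$, $S_{[y]}$ and $4S_z$ are at most $h$;
\item the oscillation of $\chi$ on $\Ci\cap B(z,h)$ is at most $h$;
\item $\Ci\cap B(z,h/2)$ is connected inside $B(z,h)$.
\end{itemize}
By the results of Section 2, $\bP(\sG_e^c)\le Ce^{-r^c}$. So by \eqref{chimom},
$$ \|1_{\sG_e^c}D_eV\|_{2H}\le C\|V\|_{4H}\,\bP(\sG_e^c)^{1/4H}
   \le CH^C\sigma\exp(-r^c/4H). $$
Since $r>H^K$, the squares of these terms sum to at most $\sigma^2$ if $K$ is
large.

Now suppose that $\sG_e$ occurs. If $z$ or $z'$ is not in $\Ci$, then opening $e$
at most attaches a finite cluster to $\Ci$ by a single edge. This does not change
$[x]$ or $[y]$, and $\vp$ extends to the new piece as a constant. So $D_eV=0$.

If $z,z'\in\Ci$, write $v_{zz'}=g(\cdot,z)-g(\cdot,z')$. This function is bounded
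by Theorem \ref{t:an}(e), and $R=v_{zz'}(z)-v_{zz'}(z')\ge0$. A direct check
shows that
$$ \vp-\frac{\vp(z)-\vp(z')}{1+R}\,v_{zz'} $$
is harmonic once $e$ is opened. By uniqueness it is the new embedding, up to a
constant. Let $v=v_{[x][y]}$. By the symmetry of the heat kernel,
$v_{zz'}([x])-v_{zz'}([y])=v(z)-v(z')$, and therefore
\begin{equation}\label{sens}
 D_eV\le|\nabla\vp(e)|\,|\nabla v(e)| .
\end{equation}

We bound both factors by a local random variable. Let $\sK$ be the cluster of $z$
in the restriction of $\om^e$ to $B(z,h)$. If $z'\notin\sK$ put $Z_e=0$.
Otherwise let $Z_e$ be the supremum of $|\nabla f(e)|$ over all $f:\sK\to\bR$
which are harmonic on $\sK\cap B(z,h-1)$ and satisfy $\sum_\sK f^2\le h^{d+2}$.
Then $Z_e\le2h^{1+d/2}$, and $Z_e$ depends only on the edges in $B(z,h)$. If
$Z_e>0$ then $\sK$ reaches the boundary of $B(z,h)$. On $\sG_e$ this implies
$z\in\Ci$, and Theorem \ref{t:an}(d), with radii $S_z$ and $h/2$, gives
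$Z_e\le CS_z^{1+d/2}$. It follows that $\bE Z_e^4\le C$.

Return to the case when $\sG_e$ occurs and $z,z'\in\Ci$. The oscillation of $\vp$
on $\sK$ is at most $Ch$, so $|\nabla\vp(e)|\le CZ_e$. The function $v$ is
harmonic on $\Ci\cap B(z,r/2)$. By Theorem \ref{t:an}(e) its oscillation there is
at most $Crw_j$, where
$$ w_j=\begin{cases}2^{-j}\min\{1,2^{-j}|x-y|\}+2^{-3j/2}&\hbox{if }d=2,\\
   2^{j(1-d)}&\hbox{if }d\ge3.\end{cases} $$
Theorem \ref{t:an}(d), with radii $h$ and $r/2$, then gives
$|\nabla v(e)|\le Cw_jZ_e$. So by \eqref{sens}, $1_{\sG_e}D_eV\le Cw_jZ_e^2$.

Shell $j$ has at most $C2^{jd}$ edges. They split into $Ch^d$ classes, within
each of which the $Z_e^4$ are independent and bounded by $Ch^{4+2d}$. By
Hoeffding's inequality, and since $H\le2^j$,
$$ \Big\|\sum_{e\ {\rm in\ shell}\ j}Z_e^4\Big\|_H
   \le C2^{jd}+C\sqrt H\,2^{jd/2}h^{4+3d}\le C2^{jd}. $$
As $\sum_j2^{jd}w_j^2\le C\sigma^2$, the lemma follows. \qed

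To remove the conditional expectation we move to a typical place nearby.

\begin{proposition}\label{p:cor}
Let $H$ be large and $x,y\in\bZ^d$. With probability at least $1-Ce^{-H}$, if
$x,y\in\Ci$ then
$$ |\chi(x)-\chi(y)|\le\varrho_H(x)+\varrho_H(y)+C\hat H+C\sqrt H\,\sigma(|x-y|). $$
\end{proposition}

\proof Let $K$, $U$, $V$ be as in Lemma \ref{l:far}, and $\sigma=\sigma(|x-y|)$.
We can choose $z_1,\dots,z_H\in B(10H^{K+1})$, one at a time, so that the sets
$U_i=U+z_i$ are disjoint. Indeed each choice rules out at most three boxes of
radius $2H^K+2$. Let $x_i=[x+z_i]$, $y_i=[y+z_i]$ and $V_i=\chi(x_i)-\chi(y_i)$.

Consider the event that $|\bE(V_i|\om_{U_i})|\le C\sigma$, and that
$\varrho_H\le H^{9/10}$ on $B(x+z_i,H^2)\cup B(y+z_i,H^2)$. It depends only on
$\om_{U_i}$. By \eqref{chimom} and \eqref{vrho} it has probability at least $4/5$
if $C$ is large. By independence, one of these $H$ events occurs with probability
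at least $1-e^{-H}$.

By Lemma \ref{l:far}, Markov's inequality and Theorem \ref{t:perc}(a), with
probability at least $1-Ce^{-H}$ we have, for every $i$,
$$ |V_i-\bE(V_i|\om_{U_i})|\le C\sqrt H\sigma,\qquad
   x_i\in B(x+z_i,H^2),\qquad y_i\in B(y+z_i,H^2). $$
So for some $i$ we have $|V_i|\le C\sqrt H\sigma$ and
$\varrho_H(x_i)\vee\varrho_H(y_i)\le H^{9/10}$. Finally bound $\chi(x)-\chi(x_i)$
and $\chi(y)-\chi(y_i)$ by Lemma \ref{l:near}, applied in $B(x,H^{K+2})$ and
$B(y,H^{K+2})$. \qed

For the lower bounds we need long dangling ends with a well connected root.

\begin{lemma}\label{l:dang}
Let $0<\eps<d\xi$. There is a unit vector $v$ such that, a.s., for all large
integers $R$ there are $y,y'\in\Ci$ within distance $R/\log R$ of $Rv$ with
$$ \vp(y)=\vp(y'),\qquad y'-y=lv,\qquad l=(d\xi-\eps)\log R+O(1), $$
and $\sR_H(y')\le H^{1/4}$, where $H=\lceil(d+2)\log R\rceil$.
\end{lemma}

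\proof We use the notation of the proof of Lemma \ref{l:xi}. Choose $b\in\bZ^d$,
with $b_1=|b|_\infty$ and $b_2\ge0$, so that
$\kappa_0\pi(b)\ge\exp(-|\hat b|/(\xi-\eps/2d))$. Let $v=\hat b/|\hat b|$ and
$k=\lceil(d\xi-\eps)\log R/|\hat b|\rceil$. By \eqref{chain},
$\bP(\sA_k(b))\ge cR^{-d+\eps'}$ for some $\eps'>0$.

Let $o=k\hat b$. Let $\sA'$ be the event that $\sR_H(o)\le H^{1/4}$ when only the
edges inside the half-space $\{z\cdot b\ge o\cdot b\}$ are used. It is
independent of $\sA_k(b)$. We claim that $\bP(\sA')\ge R^{-o(1)}$. Translate so
that $o=0$, and consider the sites $z_{ij}=\rho(10d+i,j,0,\dots,0)$ for
$0\le i,j\le H^2$. The boxes $B(z_{ij},8\rho)$ lie in the half-space, and with
probability at least $\frac12$ all these sites are good. In that case choose a
large vertex in each $B(z_{ij},\rho)$. Neighbouring choices are joined by open
paths of length at most $C\rho^d$, and these paths have bounded overlap. The
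resistance across a quadrant of $\bZ^2$, from its corner to distance $H^2$, is at
most $C\log H$. So the vertex chosen in $B(z_{00},\rho)$ has resistance at most
$C\rho^d\log H$ to $\{|z|_\infty\ge H^2\}$. Now open all edges of
$B(z_{00},\rho)$ and of the segment from $0$ to $z_{00}$. Then $\sA'$ occurs, and
finite energy gives $\bP(\sA')\ge e^{-C\rho^d}=R^{-o(1)}$.

The event $\sA_k(b)\cap\sA'$ depends only on the edges in $B(2H^2)$. There are
$R^{d-o(1)}$ disjoint translates of this box within distance $R/\log R$ of $Rv$.
By independence and Borel--Cantelli, a.s.\ for all large $R$ the event occurs in
one of them. Let $y$ and $y'$ be the corresponding translates of $0$ and $o$.
Then $y'$ is connected to distance $H^2$. By Theorem \ref{t:perc}(a) and
Borel--Cantelli, $y'\in\Ci$ once $R$ is large. Finally $y$ lies in a finite piece
attached only at $y'$, so $\vp(y)=\vp(y')$ by the maximum principle. \qed

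\noindent{\sl Proof of Theorem \ref{t:cor}.} (a) By \eqref{vrho},
$\bP(\varrho_H(x)\ge CH)\le e^{-H}$. Apply Proposition \ref{p:cor} with $H$ the
integer part of a small multiple of $\min\{s,s^2/\sigma(|x-y|)^2\}$. If this $H$
is not large then the bound is trivial.

(b) Let $B_H=B(2e^{H/(d+2)})$. Use Proposition \ref{p:cor}, \eqref{vrho} and
Lemma \ref{l:xi}, with Borel--Cantelli in $H$. A.s.\ on $\{0\in\Ci\}$, for all
large $H$ we have $\varrho_H(0)\le H^{9/10}$ and
$$ |\chi(x)|\le\varrho_H(x)+C\hat H\ \hbox{ on }\Ci\cap B_H,\qquad
   \max_{B_H}\varrho_H\le(d\xi+\eps)\frac H{d+2}. $$
Taking $H=\lceil(d+2)\log R\rceil$ gives the upper bounds.

For the points of Lemma \ref{l:dang} we have $\chi(y)-\chi(y')=lv$, which gives
the lower bound when $d=2$. When $d\ge3$ we also have $\varrho_H(y')=0$, so that
$\chi(y')=o(\log R)$ and
\begin{equation}\label{tip}
 \chi(y)=(d\xi-\eps)(\log R)\,v+o(\log R).
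\end{equation}
Since $|y|\le2R$ and $\eps$ is arbitrary, this gives the lower bound. \qed

\section{Local limit theorem in harmonic coordinates}

Set $\bar q_t(x,y)=a^{-1}k_t(\vp(y)-\vp(x))$.

\begin{theorem}\label{t:harm}
Let $\eps>0$. A.s.\ on $\{0\in\Ci\}$, for all large $t$ and all $y\in\Ci$ with
$|y|\le\sqrt t\log t$,
$$ |q_t(0,y)-\bar q_t(0,y)|\le t^{-(d+1)/2}(\log t)^{\beta+\eps}e^{-c|y|^2/t}. $$
\end{theorem}

The use of the corrector and the flux below is standard in homogenization; see
\cite{AKM,DG}. To lose less than one power of $\log t$, we first compare $q$ and
$\bar q$ against smooth functions only. The semigroup property then turns this
into a pointwise bound.

Put $W_{ij}=0$ off $\Ci$, and for $z\in\Ci$ let
$$ W_{ij}(z)=\tfrac12\sum_{z'}\om_{zz'}(\vp_i(z')-\vp_i(z))(\vp_j(z')-\vp_j(z))
   -\tfrac12D\mu_z\delta_{ij}. $$
A subscript $0$ on $\nabla$ or $\Delta$ means that all edges of $\bZ^d$ are used.

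\begin{lemma}\label{l:H-1}
For $T\ge2$ there is a random function $\Psi=\Psi_T\ge0$, with
$\|\Psi(z)\|_m\le C_m\sigma(T+|z|)$ for all $m$, such that a.s., for all $f$ with
Gaussian decay,
\begin{align}
 \Big|\sum_z(\mu_z-a)f(z)\Big|
   &\le\sum_{z\in\bZ^d}\Psi(z)\big(|\nabla_0f|(z)+T^{-1/2}|f(z)|\big),\label{dens}\\
 \Big|\sum_zW_{ij}(z)f(z)\Big|
   &\le\sum_{z\in\Ci}\Psi(z)\big(|\nabla f|(z)+T^{-1/2}|f(z)|\big).\label{Wb}
\end{align}
\end{lemma}

\proof All the fields below a.s.\ grow at most polynomially, which justifies
summation by parts. Let $P_t=e^{t\Delta_0}$, and let $\zeta$ be one of the
stationary fields $\mu-a$ or $J_{ij}-\frac12D\mu\delta_{ij}$. We claim that
\begin{equation}\label{Pz}
 \|P_t\zeta(0)\|_m\le C_m(1+t)^{-d/4}.
\end{equation}
Switching $e$ changes $\mu_z$ only if $z\in e$, or if $z$ is in a finite cluster
of $\om^e$ which meets $e$. The probability of this is exponentially small in the
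distance from $z$ to $e$. So \eqref{es} and Young's inequality give
$\|\sum_zQ(z)(\mu_z-a)\|_m\le C_m(\sum_zQ(z)^2)^{1/2}$, which proves \eqref{Pz}
for $\mu-a$. The other case follows from this and Theorem \ref{t:hom}, since
$\frac12Da=\bar a$.

Let $\Phi=\int_0^T\nabla_0P_s\zeta\,ds$. Then
\begin{equation}\label{Phi}
 \sum_z\zeta(z)f(z)=\sum_e\Phi(e)\nabla_0f(e)+\sum_zP_T\zeta(z)f(z).
\end{equation}
By \eqref{Pz}, $\|P_T\zeta\|_m\le C_mT^{-1/2}$. Writing $P_s=P_{s/2}P_{s/2}$, and
using the $\ell^1$ bounds on the differences of the kernel of $P_{s/2}$, we get
$$ \|\nabla_0P_s\zeta\|_m\le C_m(1+s)^{-\frac12-\frac d4},\qquad
   \|\Delta_0\nabla_0P_s\zeta\|_m\le C_m(1+s)^{-\frac32-\frac d4}. $$
If $d\ge3$, the first bound gives $\|\Phi\|_m\le C_m$. If $d=2$ we use the
Littlewood--Paley inequality for symmetric Markov semigroups
\cite[Chapter IV]{St}, applied to $P_t$ acting on stationary fields. The
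components of $\Phi$ have mean zero and $\bP$ is ergodic, so for $m\ge2$
\begin{align*}
 \|\Phi\|_m^2&\le C_m\Big\|\int_0^\infty t|\Delta_0P_t\Phi|^2dt\Big\|_{m/2}\\
  &\le C_m\int_0^\infty t\,\min\{(1+t)^{-1},T(1+t)^{-2}\}^2dt\le C_m\log T .
\end{align*}
Thus $\|\Phi\|_m\le C_m\sigma(T)$ in all dimensions, and \eqref{dens} follows.

For \eqref{Wb}, the first part of $W_{ij}$ contributes
$\sum_e\om_ef_e\nabla\vp_i\nabla\vp_j$, summed over the edges of $\Ci$. Write
$\vp_i(z)=z_i+\chi_i(z)$. Since $\sE(f\chi_i,\vp_j)=0$, this sum equals
$$ \sum_zJ_{ij}(z)\frac{f(z)+f(z+e_i)}2-\sum_e\om_e(\chi_i)_e\nabla f\,\nabla\vp_j . $$
By \eqref{chimom}, up to terms of the required form we are left with
$\sum_z\zeta(z)f(z)$, where $\zeta=J_{ij}-\frac12D\mu\delta_{ij}$. As $\zeta=0$
off $\Ci$, we may replace $f(z)$ by $f([z])$ and then apply \eqref{Phi}. For each
lattice edge $e=\{z,z'\}$ choose a shortest open path $\gamma_e$ from $[z]$ to
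$[z']$, and bound $|f([z])-f([z'])|$ by $\sum_{y\in\gamma_e}|\nabla f|(y)$. The
coefficients of $|\nabla f|(y)$ and $|f(y)|$ are then at most
$$ \sum_{e:\,y\in\gamma_e}|\Phi(e)|\qquad\hbox{and}\qquad\sum_{z:\,[z]=y}|P_T\zeta(z)|. $$
By Theorems \ref{t:perc}(a) and \ref{t:an}(a), the probabilities of
$\{y\in\gamma_e\}$ and $\{[z]=y\}$ decay stretched exponentially in the distance
to $y$. H\"older's inequality now gives the required moment bounds. \qed

From now on $T$ is a power of $2$, and $\ell=\log T$.

\begin{lemma}\label{l:weak}
Let $\eps>0$. A.s.\ for all large $T$, the following hold whenever
$x,y\in\Ci\cap B(\ell^2\sqrt T)$, $z_0\in\bR^d$, $|z_0|_\infty\le2\ell^2\sqrt T$,
$t\le2T$ and $\sqrt T\le\tau\le2T$:
\begin{align}
 \Big|a^{-1}\sum_zk_\tau(\vp(z)-z_0)\mu_z-1\Big|
   &\le T^{1/2}\tau^{-1}\ell^{\beta+\eps},\label{w1}\\
 \Big|\sum_zq_t(x,z)\bar q_\tau(z,y)\mu_z-\bar q_{t+\tau}(x,y)\Big|
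   &\le T\tau^{-(d+3)/2}\ell^{\beta+\eps}e^{-c|x-y|^2/T}.\label{w2}
\end{align}
\end{lemma}

\proof Taking $\chi$ and $|\nabla\vp|$ to be zero off $\Ci$, let
$$ \Theta(z)=|\chi(z)|+\big(1+|\nabla\vp|(z)\big)^3
   \Big(1+\max_{|z'-z|\le1}\Psi_T(z')\Big). $$
Fix $m\ge4d$ with $(2d+4)/m\le\eps/2$. Set
$\pi_T(z)=T^{-d/2}(1+|z|/\sqrt T)^{-d-1}$ and
$\sN=(\sum_z\pi_T(z)\Theta(z)^m)^{1/m}$. Then $\bE\sN^m\le C\ell^{\beta m}$. By
Borel--Cantelli along the powers of $2$, a.s.\ for large $T$ we have
$\sN\le\ell^{\beta+2/m}$, and also $S_x\le T^{1/8}$ on $B(\ell^2\sqrt T)$. So if
$\nu$ is a measure of bounded mass and
$\nu(z)\le C(T/s)^{d/2}\ell^{2d+2}\pi_T(z)$ for some $0<s\le2T$, then by
H\"older's inequality
\begin{equation}\label{jen}
 \Big(\sum_z\nu(z)\Theta(z)^4\Big)^{1/4}\le C(T/s)^{1/8}\ell^{\beta+\eps/2}.
\end{equation}
By Theorem \ref{t:cor}(a), a.s.\ $|\chi(z)|\le C(\om)\log(2+|z|)$ on $\Ci$. Hence
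for large $T$,
\begin{equation}\label{small}
 |\chi(z)|\le\tfrac18|z-z_0|+\ell^2\qquad\hbox{for all }z\in\Ci .
\end{equation}
As $\ell^4\le\tau$, Gaussian bounds in terms of $\vp(z)$ are equivalent, up to
constants, to Gaussian bounds in terms of $z$.

To prove \eqref{w1}, first replace $\vp(z)$ by $z$. Then replace $\mu_z$ by $a$,
using \eqref{dens}, and finally replace the sum by an integral. By \eqref{small}
the total error is at most
$$ C\tau^{-1/2}\sum_z\Theta(z)\tau^{-d/2}e^{-c|z-z_0|^2/\tau}. $$
Now \eqref{jen} with $s=\tau$ gives \eqref{w1}.

For \eqref{w2}, let $U_s(z)=a^{-1}k_{\tau+t-s}(z-\vp(y))$ for $z\in\bR^d$, and
write $q_s=q_s(x,\cdot)$. The difference in \eqref{w2} equals
\begin{equation}\label{duh}
 \int_0^t\sum_{z\in\Ci}q_s(z)\Big(\Delta(U_s\circ\vp)(z)
   -\tfrac12D\mu_z\sum_i\pd_{ii}U_s(\vp(z))\Big)ds .
\end{equation}
Let $w(z)=e^{-c|z-y|^2/T}$, where $c$ may decrease from line to line. By
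\eqref{small}, the derivatives of $U_s$ of order $j\le3$ are bounded by
$C\tau^{-(d+j)/2}w(z)$ on each segment from $\vp(z)$ to the image of a neighbour
of $z$. Expand $\Delta(U_s\circ\vp)$ by Taylor's formula. The linear term
vanishes because $\Delta\vp=0$. So the bracket in \eqref{duh} is
$$ \sum_{i,j}W_{ij}(z)\pd_{ij}U_s(\vp(z))+O\big(\tau^{-(d+3)/2}w(z)\Theta(z)\big). $$
Apply \eqref{Wb} to $f=q_s\cdot(\pd_{ij}U_s)\circ\vp$, and then Cauchy--Schwarz.
The integrand in \eqref{duh} is bounded by
\begin{equation}\label{intd}
 C\big(\tau^{-(d+2)/2}I(s)^{1/2}+\tau^{-(d+3)/2}\big)A(s),
\end{equation}
where, summing over the open edges of $\Ci$,
$$ I(s)=\sum_e\frac{|\nabla q_s(e)|^2}{(q_s)_e},\qquad
   A(s)^2=E^x_\om\big[(\Theta w)(Y_s)^2\big]. $$

Let $s'=s$ if $s\ge T^{1/4}$, and $s'=1$ otherwise. Use Theorem \ref{t:an}(b) in
the first case, and the Poisson bound on the number of jumps in the second. For
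$s\le2T$ these give
$$ q_s(z)\le C(T/s')^{d/2}\ell^{2d+2}\pi_T(z),\qquad
   E^x_\om w(Y_s)^4\le Ce^{-c|x-y|^2/T}. $$
By \eqref{jen}, therefore,
\begin{equation}\label{Ab}
 A(s)\le C(T/s')^{1/8}\ell^{\beta+\eps/2}e^{-c|x-y|^2/T}.
\end{equation}

We control $I$ by the entropy $h(s)=-\sum_zq_s(z)\log q_s(z)\,\mu_z$, as in
\cite{BDKY}. We have $h'(s)=\sE(q_s,\log q_s)\ge I(s)$. For $s\ge S_x$, the bound
$q_s\le Cs^{-d/2}$ gives $h(s)\ge\frac d2\log s-C$. By Jensen's inequality and
Theorem \ref{t:an}(b),
$$ h(s)\le\log\sum_z\mu_ze^{-|z-x|/\sqrt s}+s^{-1/2}E^x_\om|Y_s-x|
   \le\tfrac d2\log s+C . $$
So for $s\ge T^{1/4}$ we have $\int_s^{2s}I\le C$, and hence
$\int_s^{2s}I^{1/2}\le C\sqrt s$. Also $I\le C$ at all times. Summing over dyadic
intervals,
$$ \int_0^{2T}(T/s')^{1/8}I(s)^{1/2}ds\le C\sqrt T,\qquad
   \int_0^{2T}(T/s')^{1/8}ds\le CT . $$
Together with \eqref{intd}, \eqref{Ab} and $\tau\le2T$, this proves \eqref{w2}.
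\qed

\noindent{\sl Proof of Theorem \ref{t:harm}.} We can assume $\eps<\frac12$. Let
$u_t=q_t-\bar q_t$. Fix an integer $J$, to be chosen below. For $0\le j\le J$ let
$\eta_j$ be the supremum of $T^{d/2}|u_t(x,y)|$ over
$$ 2^{j-J}T\le t\le2^{j+1-J}T,\qquad x,y\in\Ci\cap B\big((J-j+2)\ell\sqrt T\big). $$

We start with a crude bound on $\eta_0$. Take $\tau=T^{1-1/(2d+6)}$. By Theorem
\ref{t:an}(c) and \eqref{w1},
$$ \Big|\sum_zq_t(x,z)\bar q_\tau(z,y)\mu_z-q_t(x,y)\Big|
   \le CT^{-d/2}\big((\tau/T)^{\theta/2}+T^{1/2}\tau^{-1}\ell\big). $$
The right side of \eqref{w2} is at most $T^{-d/2-1/4}\ell$, and
$|\bar q_{t+\tau}-\bar q_t|\le C\tau T^{-d/2-1}$. So for large $T$ we have
$\eta_0\le T^{-\gamma}$, where $\gamma>0$ does not depend on $J$.

Write $f*f'(x,y)=\sum_zf(x,z)f'(z,y)\mu_z$. Since $q_{2t}=q_t*q_t$,
\begin{equation}\label{sq}
 u_{2t}=(q_t*\bar q_t-\bar q_{2t})+(\bar q_t*q_t-\bar q_{2t})
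   -(\bar q_t*\bar q_t-\bar q_{2t})+u_t*u_t .
\end{equation}
Let $j<J$, and let $(2t,x,y)$ be in the range which defines $\eta_{j+1}$. The
first two terms in \eqref{sq} are controlled by \eqref{w2}. For the third we use
\eqref{w1} and the identity
$$ \bar q_t(x,z)\bar q_t(z,y)=\bar q_{2t}(x,y)\,
   a^{-1}k_{t/2}\big(\vp(z)-\tfrac12(\vp(x)+\vp(y))\big). $$
Thus these three terms are bounded by
\begin{equation}\label{lin}
 CT^{-(d+1)/2}\ell^{\beta+\eps}e^{-c|x-y|^2/T}.
\end{equation}
In the last term, the points $z\notin B(x,\ell\sqrt T)$ contribute at most
$Ce^{-c\ell^2}$, by Theorem \ref{t:an}(b) and \eqref{small}. Hence
\begin{equation}\label{quad}
 |u_t*u_t(x,y)|\le CT^{-d/2}\ell^d\eta_j^2+Ce^{-c\ell^2}.
\end{equation}
It follows that $\eta_{j+1}\le CT^{-1/2}\ell+C\ell^d\eta_j^2$. Choose $J$ so that
$2^{J-1}\gamma\ge\frac12$. By induction, $\eta_{J-1}\le T^{-1/2}\ell^C$.

In the final step, $j=J-1$, the right side of \eqref{quad} is at most
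$T^{-d/2-3/4}$. We also have $|u_{2t}(x,y)|\le CT^{-d/2}e^{-c|x-y|^2/T}$, from
the Gaussian bounds on $q$ and $\bar q$. So $|u_{2t}(x,y)|$ is at most
\eqref{lin} plus
$$ CT^{-d/2}\min\big\{T^{-3/4},e^{-c|x-y|^2/T}\big\}
   \le CT^{-d/2-9/16}e^{-c|x-y|^2/4T}. $$
This holds for $2t\in[T,2T]$, $x=0$ and $y\in\Ci\cap B(2\ell\sqrt T)$. As $\eps$
is arbitrary, the constant $C$ can be absorbed, and the theorem follows. \qed

\section{The rate of convergence}

We work on $\{0\in\Ci\}$, so that $\vp(0)=0$. The first step is to reduce to
continuous time.

\begin{lemma}\label{l:disc}
A.s., for all large $n$,
$\ \sup_y|p_n(0,y)+p_{n+1}(0,y)-2q_n(0,y)|\le Cn^{-1-d/2}$.
\end{lemma}

\proof For $|y|>\sqrt n\log n$ this follows from Theorem \ref{t:an}(b). For the
other $y$ we have $S_y\le n/4$ when $n$ is large. The transition operator $P$ of
$X$ is self-adjoint on $\ell^2(\mu)$, and we have to bound the kernel of
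$f_n(P)$, where $f_n(\lam)=\lam^n(1+\lam)-2e^{-n(1-\lam)}$. For $0\le s\le1$ we
have $0\le e^{-ns}-(1-s)^n\le ns^2e^{-ns}$. Treating $\lam\ge0$ and $\lam<0$
separately, we obtain
$$ |f_n(\lam)|\le\frac Cn\big(e^{-n(1-\lam)/2}+\lam^{2\lfloor n/4\rfloor}\big),
   \qquad-1\le\lam\le1 . $$
By the spectral theorem and Cauchy--Schwarz, the kernel at $(0,y)$ is at most
$$ \frac Cn\prod_{z=0,y}\big(q_{n/2}(z,z)+p_{2\lfloor n/4\rfloor}(z,z)\big)^{1/2}
   \le Cn^{-1-d/2}. $$
\qed

\noindent{\sl Proof of Theorem \ref{t:main}.} Let
$$ \delta(t)=\frac{t^{(d+1)/2}}{\log t}\,\sup_{x\in\bR^d}|q_t(0,[x])-a^{-1}k_t(x)|. $$
We have $k_t(x)=n^{d/2}k_{nt}(\sqrt nx)$ and $|\pd_tk_t|\le Ct^{-1-d/2}$, and
$t^{-(d+1)/2}\log t$ is eventually decreasing. In view of Lemma \ref{l:disc}, it
is therefore enough to prove that $\delta(t)\to\Lambda$ if $d\ge3$, and that
$\frac12\Lambda\le\liminf\delta\le\limsup\delta\le C$ if $d=2$.

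Let $k^*=(2\pi D)^{-d/2}(eD)^{-1/2}$, so that $\Lambda=\frac12d\xi k^*/a$. The
maximum of $|\nabla k_t|$ is $k^*t^{-(d+1)/2}$, and it is attained on the sphere
$|x|=\sqrt{Dt}$.

We begin with the upper bounds. By Theorem \ref{t:perc}(a) and Borel--Cantelli,
a.s.\ for large $R$ we have $|[x]-x|\le C(\log R)^{1/(d-1)}$ whenever $|x|\le R$.
So by Theorem \ref{t:an}(b), the points with $|x|>\frac12\sqrt t\log t$
contribute $o(1)$ to $\delta(t)$. For the other points, Theorem \ref{t:harm}
gives
$$ t^{(d+1)/2}|q_t(0,[x])-a^{-1}k_t(x)|
   \le a^{-1}k^*\big(|\chi([x])|+|[x]-x|\big)+o(\log t). $$
By Theorem \ref{t:cor}(b), the right side is at most $(\Lambda+o(1))\log t$ if
$d\ge3$, and at most $C\log t$ if $d=2$.

For the lower bounds, take $v$, $y$, $y'$ from Lemma \ref{l:dang}, with
$R=\lfloor\sqrt{Dt}\rfloor$. Uniformly within distance $2R/\log R$ of $Rv$ we
have $\nabla k_t=t^{-(d+1)/2}(-k^*v+o(1))$. If $d\ge3$, then Theorem \ref{t:harm}
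and \eqref{tip} give
$$ t^{(d+1)/2}\big(a^{-1}k_t(y)-q_t(0,y)\big)
   =\tfrac12a^{-1}k^*(d\xi-\eps)\log t+o(\log t). $$
If $d=2$, then since $\vp(y)=\vp(y')$, Theorem \ref{t:harm} gives
$q_t(0,y)-q_t(0,y')=o(t^{-3/2}\log t)$. On the other hand
$$ t^{3/2}a^{-1}\big(k_t(y)-k_t(y')\big)=\tfrac12a^{-1}k^*(d\xi-\eps)\log t+o(\log t), $$
so the error at one of the two points is at least half of this, up to
$o(\log t)$. Letting $\eps\to0$ completes the proof. \qed

\section{The Green's function}

\noindent{\sl Proof of Theorem \ref{t:green}.} Let $y\in\Ci$ with $|y|$ large,
and let $t_0=|y|^2(\log|y|)^{-3/2}$. For $t\le t_0$, both $q_t(0,y)$ and
$\bar q_t(0,y)$ are at most $C\exp(-c(\log|y|)^{3/2})$. For $q_t$ this follows
from Theorem \ref{t:an}(b) when $t\ge S_0$, and from the Poisson bound on the
number of jumps when $t<S_0$. For $t\ge t_0$ we have $|y|\le\sqrt t\log t$, so
Theorem \ref{t:harm} applies. Since
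$\int_0^\infty\bar q_t(0,y)dt=C_0|\vp(y)|^{2-d}$, integrating over $t$ gives
$$ g(0,y)=C_0|y+\chi(y)|^{2-d}+O\big(|y|^{1-d}(\log|y|)^\eps\big). $$
By Theorem \ref{t:cor}(b), $\chi(y)=O(\log|y|)$, and so
$$ |y|^{d-1}\big(g(0,y)-C_0|y|^{2-d}\big)
   =-(d-2)C_0\,\frac y{|y|}\cdot\chi(y)+o(\log|y|). $$
The upper bound now follows from Theorem \ref{t:cor}(b). For the lower bound take
the points $y$ of Lemma \ref{l:dang}. These satisfy $y/|y|\to v$ and
\eqref{tip}, and $\eps$ there is arbitrary. \qed

\end{document}
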